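# From oscillations in Smoluchowski's equation to non-uniqueness of the standard stochastic coalescent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous asked whether a stochastic coalescent with a homogeneous rate kernel can be started from dust in exactly one way, as Kingman's coalescent can. We answer in the negative, with an explicit smooth kernel that is homogeneous of degree $0$ and takes its values in $[1/3,6]$. First we show that Smoluchowski's equation with this kernel has solutions that oscillate forever, so that dynamical scaling fails. Second we prove a law of large numbers that holds across an unbounded number of scales. Finally we deduce that the Marcus–Lushnikov process with suitable i.i.d. initial masses does not converge, and that its limit points include a continuum of mutually singular standard coalescents.

**Keywords:** Stochastic coalescent; Marcus–Lushnikov process; Entrance law; Smoluchowski's equation; Dynamical scaling.

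**AMS MSC:** 60J90; 60K35; 45K05.

## 1 Introduction

The stochastic coalescent originates in the work of Marcus [16] and Lushnikov [15]. Its state space is the set $\mathscr S$ of finite non-increasing sequences of positive numbers with sum $1$, viewed as the masses of a collection of particles. Its law is specified by a symmetric kernel $K$: any two particles with masses $x$ and $y$ merge at rate $K(x,y)$. The kernel is homogeneous of degree $\gamma$ if $K(cx,cy)=c^\gamma K(x,y)$. Our kernels will be bounded above and away from $0$, so that finite configurations suffice for the following definition.

**Definition 1.1.** A *standard coalescent* is an $\mathscr S$-valued Markov process $(X(t),t>0)$ with these transitions whose largest mass tends to $0$ almost surely as $t\downarrow0$.

For a constant kernel there is exactly one standard coalescent, given by the ranked frequencies of Kingman's coalescent [11]. For the kernels $x+y$ and $xy$, leaving the dust takes an infinite time. Standard versions indexed by $\mathbb R$ were constructed by Evans and Pitman [8] and Aldous [1], and the other eternal versions are classified in [3, 4].

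Aldous (Section 5 of [2]) raised the problem of extending the theory to general homogeneous kernels. For $0\le\gamma<1$ the expected picture is that of the constant kernel: a unique standard coalescent, which is the limit of finite systems of smaller and smaller particles. Fournier [9] proved existence for kernels comparable to $x^\gamma+y^\gamma$ with $0<\gamma<1$.

We show that uniqueness can fail, and that neither smoothness nor two-sided bounds on $K$ restore it. The proof has three steps. We exhibit a persistent oscillation in the mean-field equation. We then show that the particle system follows this oscillation until only a bounded number of particles is left. Lastly we recover the phase of the oscillation from the limiting coalescent.

### 1.1 The standard coalescents

Fix a smooth even function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $[-1,1]$ and $|\chi'|\le1$. For $0<\lambda\le1/100$ and $\omega\ge2$, set
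$$K(x,y)=2+\chi\Big(\frac u\omega\Big)\Big(\cos(2\omega u)-2(1+\lambda)\cos(\omega u)\Big),\qquad u=\log\frac xy. \tag{1}$$
This kernel is symmetric and homogeneous of degree $0$. Since $2+\cos2\theta-2(1+\lambda)\cos\theta\ge1-(1+\lambda)^2/2$, we have $1/3\le K\le6$. If $\chi\equiv1$ then $K$ is real analytic. If $\chi$ has compact support then $K$ is constant near the axes.

We also introduce the density
$$g(x)=Z^{-1}\big(1+2\sqrt\lambda\cos(\omega\log x)\big)e^{-x},\qquad x>0, \tag{2}$$
where $Z$ is such that $\int xg(x)\,dx=1$. Let $\xi_1,\xi_2,\dots$ be i.i.d. with density proportional to $g$. We denote by $X^N$ the stochastic coalescent started from the masses $\xi_i/(\xi_1+\dots+\xi_N)$, $i\le N$.

The phrase "for $\lambda$ small and $\omega$ large" means: for all $\lambda$ below some threshold, and all $\omega$ above some threshold depending on $\lambda$.

**Theorem 1.2.** *For $\lambda$ small and $\omega$ large, the kernel (1) admits a family $(X^{(\theta)},\theta\in[0,2\pi))$ of standard coalescents whose laws are mutually singular. Each of them is a subsequential limit of $(X^N(t),t>0)$ in the sense of finite-dimensional distributions. In particular $X^N$ does not converge as $N\to\infty$.*

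### 1.2 Dynamical scaling

Write $\langle\mu,\phi\rangle=\int\phi\,d\mu$ and $\Delta\phi(x,y)=\phi(x+y)-\phi(x)-\phi(y)$. The mean-field limit of the stochastic coalescent is Smoluchowski's equation
$$\partial_t\mu_t=Q(\mu_t,\mu_t),\qquad \langle Q(\mu,\nu),\phi\rangle=\frac12\iint K(x,y)\,\Delta\phi(x,y)\,\mu(dx)\nu(dy). \tag{3}$$
It is convenient to start its solutions at time $1$. Let $D_s$ be the dilation defined by $\langle D_s\mu,\phi\rangle=s\langle\mu,\phi(\cdot/s)\rangle$. The dynamical scaling hypothesis predicts that $D_{s(t)}\mu_t$ converges to a non-zero profile for a suitable function $s(t)$; see Leyvraz [14].

For the constant kernel we refer to Menon and Pego [17]. Cañizo and Throm [7] proved the hypothesis for small bounded perturbations of that kernel. In the other direction, Herrmann, Niethammer and Velázquez [10] gave formal and numerical evidence of oscillations for kernels of degree $1$ concentrated near the diagonal. Rigorous results exist for the diagonal kernel [13], and for a coagulation-fragmentation equation whose kernel vanishes away from the diagonal [5]. In these two models a geometric lattice of masses is invariant, which cannot happen when $K$ is positive.

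**Theorem 1.3.** *For $\lambda$ small and $\omega$ large, let $\mu$ be the solution of (3) with $\mu_1=g$. There is no function $s(t)>0$ such that $D_{s(t)}\mu_t$ converges vaguely on $(0,\infty)$ to a non-zero Radon measure as $t\to\infty$.*

Here is an informal account of the mechanism. Call $\omega\log x$ modulo $2\pi$ the phase of a particle of mass $x$. When $\omega$ is large, a newly formed particle has an almost uniform phase. Opposite phases merge faster than equal ones, so a phase that is in excess is removed more slowly. For $\lambda>0$ this advantage outweighs the supply of uniform phases, and the excess persists. The preferred phase hardly moves while the typical mass grows, so the rescaled distribution keeps oscillating.

### 1.3 The law of large numbers

Set $t_N=N^{-1}\int g$. We compare the rescaled measures
$$\bar\mu_t=D_t\mu_t\quad(t\ge1),\qquad\qquad \bar\rho^N_t=t\sum_i\delta_{X_i^N(t-t_N)/t}\quad(t\ge t_N).$$
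The usual hydrodynamic limit, see Norris [18], applies when $t/t_N$ is bounded. We need it for fixed $t$. Let $W(x)=x^{-1/4}+x^2$, and let $\mathrm d(\mu,\nu)$ be the supremum of $|\langle\mu-\nu,\phi\rangle|$ over the $C^1$ functions with $|\phi(x)|+x|\phi'(x)|\le W(x)$.

**Theorem 1.4.** *For $\lambda$ small and $\omega$ large, there exist $C_*,t_*>0$ such that for every $N$ and every $t\in[t_N,t_*]$,*
$$\mathbb P\Big(\mathrm d\big(\bar\rho^N_t,\bar\mu_{t/t_N}\big)>C_*t^{1/20}\Big)\le C_*t^{1/30}.$$

The exponents are not optimised. Our arguments do not cover kernels of positive degree, nor systems started from $N$ equal masses.

**Organisation of the paper.** Section 2 deals with the linearisation of (3) around the exponential profile. Theorems 1.3, 1.4 and 1.2 are proved in Sections 3, 4 and 5 respectively. Two computations are deferred to Section 6.

## 2 The linearised equation

### 2.1 Preliminaries

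Let $\mathscr M$ be the Banach space of complex measures $h$ on $(0,\infty)$ with $\|h\|=\langle|h|,W\rangle<\infty$. Let $\mathscr M_1$ be the set of its non-negative elements with $\langle h,x\rangle=1$. We identify an absolutely continuous measure with its density.

The letter $C$ denotes absolute constants, and $C_B$ denotes constants that depend only on a parameter $B\ge2$. A quantity is $o(1)$ if it tends to $0$ as $\omega\to\infty$, the other parameters being fixed.

We have $x^p\le W(x)$ for $-1/4\le p\le2$, and
$$W(x+y)\le4W(x)W(y). \tag{4}$$
Hence $\|Q(\mu,\nu)\|\le C\|\mu\|\|\nu\|$, so that (3) is an ordinary differential equation in $\mathscr M$. It preserves $\langle\mu,x\rangle$. It also preserves positivity, as one sees by absorbing the loss term into an integrating factor. On $\mathscr M_1$ we have $\langle Q(\mu,\mu),W\rangle\le6$, so solutions in $\mathscr M_1$ are global. By homogeneity, if $\mu$ is a solution then so is $s\mapsto D_T\mu_{Ts}$.

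Set $e_j(x)=x^{ij\omega}$. Then
$$K(x,y)=\sum_{|j|\le2}\kappa_j\,\chi_j(x,y)\,e_j(x)e_{-j}(y),\qquad \kappa_0=2,\quad\kappa_{\pm1}=-1-\lambda,\quad\kappa_{\pm2}=\tfrac12, \tag{5}$$
where $\chi_0=1$ and $\chi_j(x,y)=\chi(\omega^{-1}\log(x/y))$ for $j\neq0$. Notice that $|x\,\partial_xK|\le C\omega$, and that $\chi_j(x,y)\ne1$ forces $W(x)\vee W(y)\ge e^{\omega/8}$.

The densities $f_s(x)=s^{-2}e^{-x/s}$ solve (3) for the constant kernel $2$, and $D_Tf_s=f_{s/T}$. For the kernel (1) and $1\le s\le B$ we have
$$\sup_x\Big|\int K(x,y)f_s(y)\,dy-\frac2s\Big|\le\frac{C}{\omega s},\qquad\quad\|Q(f_s,f_s)-\partial_sf_s\|\le\frac{C_B}\omega. \tag{6}$$
By scaling it suffices to check this at $s=1$. The first bound follows from an integration by parts in the variable $\log y$, and it controls the loss term in the second bound. The remaining gain term has density $\frac12ze^{-z}\int_0^1(K(r,1-r)-2)\,dr$, and we integrate by parts in the variable $\log(r/(1-r))$.

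### 2.2 The main estimate

For $h\in\mathscr M$, let $h_s$ solve $\partial_sh_s=2Q(f_s,h_s)$ with $h_1=h$, and set $L_Bh=D_Bh_B$.

**Proposition 2.1.** *There is an absolute constant $C_0$ such that for every $B\ge2$, every $\lambda\le1/\log B$ and all large $\omega$, every real $h\in\mathscr M$ satisfies*
$$\|L_Bh\|\le C_0\Big(|\langle h,e_1\rangle|+|\langle h,x\rangle|+B^{-3/4}\|h\|\Big).$$

The proof uses the following operators on $\mathscr M$, defined for $|j|\le2$:
$$P^j_sh=\langle h,e_j\rangle\,e_{-j}f_s,\qquad\langle G^j_sh,\phi\rangle=\iint\chi_j(x,y)e_j(x)e_{-j}(y)\,\phi(x+y)f_s(y)\,dy\,h(dx).$$
It relies on two lemmas, proved in Section 6.

**Lemma 2.2.** *Fix $s,s'\ge1$. If $(l,j)\ne(0,0)$, the operator norms of $G^l_{s'}G^j_s$, $G^l_{s'}P^j_s$ and $P^l_{s'}G^j_s$ are $o(1)$. The same holds for $P^l_{s'}P^j_s$ if $l\ne j$.*

**Lemma 2.3.** *Let $L_B^0$ be the analogue of $L_B$ for the constant kernel $2$. Then $\|L^0_Bh\|\le C|\langle h,x\rangle|+CB^{-3/4}\|h\|$.*

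The second lemma is a version, in our norm, of the known spectral gap for the constant kernel [6, 7].

*Proof of Proposition 2.1.* By (5) and (6), we have in operator norm
$$2Q(f_s,\cdot)=-\frac2s+H_s+o(1),\qquad H_s=\sum_{|j|\le2}\kappa_j(G^j_s-P^j_s).$$
Here we have dropped $\chi_j$ from the terms $P^j_s$. This is legitimate because $W(x)^{-1}\int(1-\chi_j(x,y))W(y)f_s(y)\,dy$ is $o(1)$ uniformly in $x$. Since $\|H_s\|\le C_B$, we obtain
$$L_B=B^{-2}D_B\sum_{n\ge0}\ \int_{1<s_1<\dots<s_n<B}H_{s_n}\cdots H_{s_1}\,ds_1\cdots ds_n+o(1).$$
Expand each product into words in the letters $G^j$ and $P^j$. By Lemma 2.2 and dominated convergence, only three kinds of words contribute more than $o(1)$.

*Words whose indices are all $0$.* Together with the empty word they add up to $L^0_B$, which is covered by Lemma 2.3.

*A single letter $G^j$ with $j\ne0$.* Its contribution to $L_B\delta_x$ has norm at most
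$$\frac CB\int_1^B\!\!\int W\Big(\frac{x+y}B\Big)f_s(y)\,dy\,ds\le\frac CB\int_1^B\Big(\frac{B^{1/4}}{s^{1/4}}+\frac{x^2+s^2}{B^2}\Big)\frac{ds}s\le CB^{-3/4}W(x).$$

*Powers of one letter $P^j$ with $j\neq0$.* Since $P^j_{s'}P^j_s=s^{-1}P^j_{s'}$, these words add up to $-\kappa_jB^{-2}D_B\int_1^Bs^{-\kappa_j}P^j_s\,ds$. As $\|f_r\|\le4r^{-5/4}$ for $r\le1$, their contribution to $L_Bh$ has norm at most
$$C|\langle h,e_j\rangle|\,B^{-1-\kappa_j}\int_{1/B}^1r^{-\kappa_j-5/4}\,dr.$$
For $j=\pm2$ this is at most $CB^{-3/4}\|h\|$. For $j=\pm1$ it is at most $CB^\lambda|\langle h,e_1\rangle|$, and $B^\lambda\le e$.

To conclude, we take $\omega$ so large that the $o(1)$ term is below $B^{-3/4}$. $\square$

## 3 The oscillating solution

From now on $\mu$ is the solution of (3) with $\mu_1=g$. We set $n(t)=\langle\mu_t,1\rangle$ and $p_j(t)=\langle\mu_t,e_j\rangle/n(t)$, and we write $a,b,c$ for $p_1,p_2,p_3$.

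**Proposition 3.1.** *Fix $\varepsilon>0$. For $\lambda$ small and $\omega$ large, we have for all $t\ge1$*
$$\|\bar\mu_t-f_1\|\le\varepsilon,\qquad\tfrac12\sqrt\lambda\le|a(t)|\le2\sqrt\lambda,\qquad\Big|\frac{da}{dt}\Big|\le\frac{|a(t)|}t.$$

### 3.1 One change of scale

In this section we fix $B\ge16$ such that $C_0B^{-3/4}\le1/4$, and we assume $\lambda\le1/\log B$. We write $\|\cdot\|_p$ for the norm of $L^p(0,\infty)$.

**Lemma 3.2.** *There exist $\delta_0>0$ and $R\ge2$, depending only on $B$, such that the following holds for $0<\delta\le\delta_0$ and $\omega$ large. Let $\nu$ be a solution in $\mathscr M_1$ with $\|\nu_1-f_1\|\le\delta$ and $\|\nu_1\|_2\le R$. Then $\|D_s\nu_s-f_1\|\le C_B\delta$ and $\|D_s\nu_s\|_2\le2R$ for all $s\in[1,B]$. Moreover*
$$\|D_B\nu_B\|_2\le R,\qquad\|D_B\nu_B-f_1\|\le\frac\delta2+C_0|\langle\nu_1-f_1,e_1\rangle|.$$

*Proof.* Set $h_s=\nu_s-f_s$. By (6), for $\omega$ large,
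$$\partial_sh_s=Q(\nu_s+f_s,h_s)+r_s=2Q(f_s,h_s)+Q(h_s,h_s)+r_s,\qquad\|r_s\|\le\delta^2.$$
The first expression and Gronwall's lemma give $\|h_s\|\le C_B\delta$. The second one and Duhamel's formula then give $\|D_Bh_B-L_Bh_1\|\le C_B\delta^2$. Since $\langle h_1,x\rangle=0$, Proposition 2.1 yields the last bound of the statement if $\delta_0$ is small.

We turn to the $L^2$ bounds. As $\|Q(u,u)\|_2\le C\|u\|_1\|u\|_2$, the equation is also globally solvable in $\mathscr M_1\cap L^2$. For $\delta_0$ small and $\omega$ large, (6) shows that the loss rate $\int K(x,y)\nu_s(dy)$ is at least $15/(8s)$. The gain term is at most $3\,\nu_s*\nu_s$, and by Young's inequality
$$3\|\nu_s*\nu_s\|_2\le3\|f_s\|_2\|\nu_s\|_1+3\|h_s\|_1\|\nu_s\|_2\le C+\frac1{8s}\|\nu_s\|_2.$$
Therefore $\frac d{ds}\|\nu_s\|_2\le C-\frac7{4s}\|\nu_s\|_2$. Since $\|D_su\|_2=s^{3/2}\|u\|_2$, we get $\|D_s\nu_s\|_2\le s^{-1/4}\|\nu_1\|_2+C_B$. We take $R=2(C_B\vee1)$ and recall that $B^{-1/4}\le1/2$. $\square$

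### 3.2 The phases

Define
$$\mathcal D=\Big\{(a,b,c)\in\mathbb C^3:\ \tfrac12\sqrt\lambda\le|a|\le2\sqrt\lambda,\ \ |b|\le|a|^2,\ \ |c|\le\tfrac1{10}|a|\Big\}.$$

**Lemma 3.3.** *For $\omega$ large, the following holds. Suppose that $\|\bar\mu_t-f_1\|\le1/200$ and $\|\bar\mu_t\|_2\le2R$ on an interval $[T,T']$, and that $(a,b,c)\in\mathcal D$ at time $T$. Then $(a,b,c)\in\mathcal D$ and $|da/dt|\le|a|/t$ on $[T,T']$.*

*Proof.* We first show that new particles have almost uniform phases. Let $u=\bar\mu_t$. We claim that for $j\in\{1,2,3\}$ and $|l|\le2$, uniformly in $t\in[T,T']$,
$$\iint e_j(x+y)\,e_l(x)u(x)\,e_{-l}(y)u(y)\,dx\,dy=o(1). \tag{7}$$
Let $\zeta:(0,\infty)\to[0,1]$ be smooth, compactly supported and equal to $1$ on $[r,1/r]$. By (4), inserting $\zeta(x+y)$ changes the integral by at most $4r^{1/4}\|u\|^2$. By Plancherel's theorem, the modified integral is at most $C\|\widehat{\zeta e_j}\|_\infty\|u\|_2^2$.

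Van der Corput's lemma [20, Chapter VIII] bounds the integral of $e^{i\Theta}\zeta$ by $C_\zeta(\inf|\Theta''|)^{-1/2}$, the infimum being taken over an interval containing the support of $\zeta$. With $\Theta(z)=j\omega\log z-\xi z$ this gives $\|\widehat{\zeta e_j}\|_\infty=O(\omega^{-1/2})$. Letting $\omega\to\infty$ and then $r\to0$ proves (7).

We now test (3) against $1$ and $e_j$, and we write a prime for $n(t)^{-1}\frac d{dt}$. Replacing $\chi_l$ by $1$ in (5) costs $O(e^{-\omega/8})$. By (7) and scaling we obtain, for $j=1,2,3$,
$$p_j'=\frac{p_j}2\sum_{|l|\le2}\kappa_l|p_l|^2-\sum_{|l|\le2}\kappa_l\,p_{j+l}\,\overline{p_l}+o(1).$$
With $q=-(1+\lambda)|a|^2+\frac12|b|^2$, this reads
$$\begin{aligned}
a'&=(\lambda+q)a+(\tfrac12+\lambda)\bar ab-\tfrac12c\bar b+o(1),\\
b'&=(q-\tfrac32)b+(1+\lambda)(a^2+c\bar a)-\tfrac12p_4\bar b+o(1),\\
c'&=(q-1)c+(1+\lambda)p_4\bar a+(\tfrac12+\lambda)ab-\tfrac12p_5\bar b+o(1).
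\end{aligned}$$
Since $\langle f_1,e_j\rangle=o(1)$ for $j\ne0$, our hypothesis gives $|p_4|,|p_5|\le1/100$. Recall that $\lambda\le1/100$. On $\mathcal D$ we have $q\le0$, and $|a|$ is bounded below independently of $\omega$. The following therefore hold on $\mathcal D$ for $\omega$ large.

* We have $|a'|\le8\lambda|a|$, and $|a|'=\lambda|a|-\vartheta|a|^3+o(1)$ for some $\vartheta\in[0.4,1.6]$. Thus $|a|'>0$ when $|a|=\frac12\sqrt\lambda$, and $|a|'<0$ when $|a|=2\sqrt\lambda$.
* When $|b|=|a|^2$, we have $|b|'\le-\frac13|a|^2<-16\lambda|a|^2\le(|a|^2)'$.
* When $|c|=|a|/10$, we have $|c|'\le-\frac1{20}|a|<|a|'/10$.

The velocity points strictly inwards on every face of $\mathcal D$, so the trajectory stays in $\mathcal D$. Finally $n(t)\le2/t$, whence $|da/dt|\le16\lambda|a|/t\le|a|/t$. $\square$

*Proof of Proposition 3.1.* Choose $\delta\le\delta_0$ so that the bound $C_B\delta$ of Lemma 3.2 is at most $\varepsilon\wedge\frac1{200}$. Take $\lambda$ such that $10(C_0+1)\sqrt\lambda\le\delta$, and then $\omega$ large. We show by induction that at every time $T=B^k$,
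$$\|\bar\mu_T-f_1\|\le\delta,\qquad\|\bar\mu_T\|_2\le R,\qquad(a,b,c)\in\mathcal D. \tag{8}$$
At $T=1$ this follows from (2). Indeed $\|g-f_1\|<8\sqrt\lambda$ and $\|g\|_2<2$, while $(a,b,c)=(\sqrt\lambda,0,0)+o(1)$.

Assume (8) at time $T$. Lemma 3.2, applied to $\nu_s=D_T\mu_{Ts}$, provides the hypotheses of Lemma 3.3 on $[T,BT]$. The assertions of the proposition thus hold on that interval. Moreover $|\langle\bar\mu_T-f_1,e_1\rangle|\le5\sqrt\lambda$, so Lemma 3.2 gives $\|\bar\mu_{BT}-f_1\|\le\delta$. Hence (8) holds at time $BT$. $\square$

### 3.3 Proof of Theorem 1.3

Apply Proposition 3.1 with $\varepsilon=1/2$. Suppose that $D_{s(t)}\mu_t$ converges vaguely to some $\Phi\ne0$, and set $\sigma=s(t)/t$. For a continuous function $\phi$ with compact support we have $|\langle D_\sigma\bar\mu_t,\phi\rangle|\le C_\phi\,\sigma/W(\sigma)$. This vanishes as $\sigma$ tends to $0$ or $\infty$, so $\sigma$ eventually stays in a compact subset of $(0,\infty)$.

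The measures $D_{s(t)}\mu_t$ are then eventually bounded in $\mathscr M$, so they converge weakly. In particular $s(t)n(t)$ has a positive limit, and
$$s(t)^{-i\omega}a(t)=\frac{\langle D_{s(t)}\mu_t,e_1\rangle}{\langle D_{s(t)}\mu_t,1\rangle}$$
converges. Consequently $n(t)^{i\omega}a(t)$ converges.

However, the modulus of this continuous function is at least $\frac12\sqrt\lambda$. Since $tn(t)\in[\frac12,2]$, its argument is at most $-(\omega-1)\log t+O(1)$, which tends to $-\infty$. This is a contradiction. $\square$

**Remark 3.4.** We have used $g$ only through (8), which it satisfies with strict inequalities. Theorem 1.3 therefore holds for all initial data in a neighbourhood of $g$ in $\mathscr M_1\cap L^2$. This neighbourhood contains smooth compactly supported densities.

## 4 The law of large numbers

### 4.1 Stability in a weak norm

Empirical measures are not close to densities in $\mathscr M$, so we need a weaker norm. Given $0<\eta\le1/\omega$, we set for a $C^1$ function $\phi$ and $h\in\mathscr M$
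$$|\phi|_0=\sup_x\frac{|\phi(x)|}{W(x)},\qquad|\phi|_\eta=|\phi|_0+\eta\sup_x\frac{x|\phi'(x)|}{W(x)},\qquad\|h\|_*=\sup_{|\phi|_\eta\le1}|\langle h,\phi\rangle|.$$
For fixed $\eta$, this norm is equivalent to the distance $\mathrm d$. Notice that $|W|_\eta\le3$.

Define $\Lambda_\nu\phi(x)=\int K(x,y)\Delta\phi(x,y)\,\nu(dy)$, so that $\langle2Q(\nu,h),\phi\rangle=\langle h,\Lambda_\nu\phi\rangle$. By (4) and $\eta\omega\le1$, the function $x\mapsto K(x,y)\Delta\phi(x,y)$ has $|\cdot|_\eta$ norm at most $CW(y)|\phi|_\eta$, and the same holds for $|\cdot|_0$. Using also the symmetry in $x$ and $y$, we get
$$|\Lambda_\nu\phi|_0\le C\|\nu\||\phi|_0,\qquad|\Lambda_\nu\phi|_\eta\le C\|\nu\||\phi|_\eta,\qquad|\Lambda_\nu\phi|_0\le C\|\nu\|_*|\phi|_\eta. \tag{9}$$

The point of the next lemma is that $C_1$ does not depend on $B$. Its proof linearises at the midpoint of two paths, as Norris [19] does for Kac's model. It combines a bound on test functions with one on their derivatives, in the manner of Lasota and Yorke [12].

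**Lemma 4.1.** *There is an absolute constant $C_1\ge1$, and for each $B\ge2$ a number $\varepsilon_B\in(0,1/2)$, such that the following holds for $\lambda$ small, $\omega$ large and then $\eta$ small. Let $\nu$ be a solution in $\mathscr M_1$ with $\|D_s\nu_s-f_1\|\le\varepsilon_B$ on $[1,B]$. Let $(\rho_s,1\le s\le B)$ be a piecewise continuous path in $\mathscr M_1$, and set*
$$M_s=\rho_s-\rho_1-\int_1^sQ(\rho_r,\rho_r)\,dr,\qquad m=\sup_{s\le B}\|M_s\|_*,\qquad d=\|\rho_1-\nu_1\|_*.$$
*If $d+m\le\varepsilon_B$, then for all $s\in[1,B]$ and $x>0$:*

1. $\|\rho_s-\nu_s\|_*\le C_B(d+m)$;
2. $\int K(x,y)\rho_s(dy)\ge15/(8s)$;
3. $\|D_B(\rho_B-\nu_B)\|_*\le C_1d+C_Bm$.

*Proof.* Testing against $W$ gives $\|\rho_s\|\le\|\nu_1\|+3d+6B+3m\le C_B$. With $h=\rho-\nu$ and $\sigma=(\rho+\nu)/2$, we have
$$h_s=h_1+\int_1^s2Q(\sigma_r,h_r)\,dr+M_s.$$
The first assertion follows from (9) and Gronwall's lemma. It shows that $\rho_s$ and $\sigma_s$ are within $C_B\varepsilon_B$ of $f_s$ for $\|\cdot\|_*$. Since $|K(x,\cdot)|_\eta\le C$, the second assertion follows from (6) when $\varepsilon_B$ is small. It holds for $\sigma_s$ as well.

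For the third assertion, fix $\phi$ with $|\phi|_\eta\le1$. Let $\phi_s$ solve $\partial_s\phi_s=-\Lambda_{\sigma_s}\phi_s$ with $\phi_B=B\phi(\cdot/B)$. By (9) we have $|\phi_s|_\eta\le C_B$. Differentiating $\langle h_s-M_s,\phi_s\rangle$ gives
$$\langle D_Bh_B,\phi\rangle=\langle h_1,\phi_1\rangle+\langle M_B,\phi_B\rangle+\int_1^B\langle M_s,\Lambda_{\sigma_s}\phi_s\rangle\,ds.$$
The last two terms are bounded by $C_Bm$. It remains to bound $|\phi_1|_\eta$ by an absolute constant.

*The function.* Let $\tilde\phi_s$ solve the same backward equation with $f_s$ in place of $\sigma_s$. Then $\tilde\phi_1(x)=\langle L_B\delta_x,\phi\rangle$, so $|\tilde\phi_1|_0\le3C_0$ by Proposition 2.1. The first and third bounds in (9) give $|\phi_1-\tilde\phi_1|_0\le C_B\varepsilon_B$, which is at most $1$ for $\varepsilon_B$ small.

*Its derivative.* Set $v(x)=x^{-5/4}$ and $w(x)=W(x)/x=v(x)+x$. The derivative $\psi_s=\phi_s'$ solves $-\partial_s\psi_s=J_s\psi_s+R_s$, where
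$$J_s\psi(x)=\int K(x,y)\big(\psi(x+y)-\psi(x)\big)\sigma_s(dy),\qquad|R_s|\le C_B\,\omega\,w.$$
Let $Y$ be the non-decreasing jump process with generator $J_s$, started from $Y_1=x$. Since $|\psi_B|\le\eta^{-1}w(\cdot/B)$,
$$\eta|\psi_1(x)|\le\mathbb E\,w(Y_B/B)+\eta\,C_B\,\omega\int_1^B\mathbb E\,w(Y_s)\,ds.$$
We have $\mathbb EY_s\le x+6B$, $v(Y_s)\le v(x)$ and $w\ge1$. The last term is therefore at most $w(x)$ for $\eta$ small, and $\mathbb E[Y_B/B]\le7w(x)$.

To bound $\mathbb E\,v(Y_B/B)$, observe that $|v(x+\cdot)|_\eta\le3v(x)$, and that
$$6\int v(x+y)f_s(y)\,dy\le24s^{-2}x^{-1/4}\le\frac{v(x)}{4s}+Cs^{-9/4}.$$
For $\varepsilon_B$ small, the second assertion applied to $\sigma_s$ then gives $J_sv\le-\frac3{2s}v+Cs^{-9/4}$. Hence $\mathbb E\,v(Y_B)\le B^{-3/2}v(x)+CB^{-5/4}$, so that $\mathbb E\,v(Y_B/B)\le Cw(x)$. This proves that $|\phi_1|_\eta\le C_1$. $\square$

We now fix the parameters for the rest of the paper. We choose $B$ with $B^{1/20}\ge2C_1$; it need not be the value used in Section 3. We then choose $\lambda$, $\omega$ and $\eta$ so that Lemma 4.1 holds, and Proposition 3.1 holds with $\varepsilon=\varepsilon_B$. The constants $C_*$ below may depend on these parameters, but not on $N$ or on time.

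### 4.2 The noise

Let $W^+(x)=x^{-1/2}+x^3$. Given $r\in(0,1/2)$, cover $[r^4,1/r)$ by at most $Cr^{-2}$ consecutive intervals $I_j=[x_j,e^rx_j)$, the first of which starts at $r^4$. Then every $h\in\mathscr M$ satisfies
$$\|h\|_*\le C_*r\,\langle|h|,W^+\rangle+2r^{-2}\sum_j|h(I_j)|. \tag{10}$$
Indeed, let $|\phi|_\eta\le1$. Outside the intervals we have $|\phi|\le2rW^+$. On $I_j$ we have $|\phi-\phi(x_j)|\le C_*rW^+$ and $|\phi(x_j)|\le2r^{-2}$.

Fix a small $t\ge t_N$, and set $\rho_s=D_{1/s}\bar\rho^N_{st}$ for $s\in[1,B]$. This process consists of atoms of weight $t$, and each pair of atoms merges at rate $tK$. Define $M$ and $m$ as in Lemma 4.1.

**Lemma 4.2.** *On the event $\|\rho_1\|\le10$, we have*
$$\mathbb E\big[\langle\rho_B,x^3\rangle\,\big|\,\rho_1\big]\le\langle\rho_1,x^3\rangle+C_*,\qquad\quad\mathbb E[m\,|\,\rho_1]\le C_*t^{1/10}\langle\rho_1,W^+\rangle.$$

*Proof.* We work conditionally on $\rho_1$. The drift of $\langle\rho_s,\phi\rangle$ is
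$$\langle Q(\rho_s,\rho_s),\phi\rangle-\frac t2\int K(x,x)\Delta\phi(x,x)\,\rho_s(dx).$$
It is at most $6$ for $\phi=x^2$, and at most $18\langle\rho_s,x^2\rangle$ for $\phi=x^3$. This gives the first bound.

The process $\langle\rho_s,x^3\rangle$ is non-decreasing, while $\langle\rho_s,x^{-1/2}\rangle$ and $\langle\rho_s,1\rangle$ are non-increasing. Since $W^+(x+y)\le4W^+(x)+4W^+(y)$ and $\langle\rho_1,W^+\rangle\ge1$, it follows that
$$\mathbb E\sup_s\langle|M_s|,W^+\rangle\le C_*\langle\rho_1,W^+\rangle.$$
For an interval $I$, the process $M_s(I)$ differs by at most $C_*t$ from a martingale whose bracket is at most $C_*t$. Doob's inequality gives $\mathbb E\sup_s|M_s(I)|\le C_*\sqrt t$. We conclude by applying (10) with $r=t^{1/10}$. $\square$

### 4.3 Proof of Theorem 1.4

Set $\tau_k=B^kt_N$. We only consider indices with $\tau_k\le Bt_*$, where $t_*$ is a small constant. Let $d_k=\|\bar\rho^N_{\tau_k}-\bar\mu_{B^k}\|_*$, and let $m_k$ be the variable $m$ associated with $t=\tau_k$.

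*The initial condition.* The measure $\tilde\rho=t_N\sum_{i\le N}\delta_{\xi_i}$ has mean $g$, and $\tilde\rho(I)$ has variance at most $C_*t_N$. By (10) we have $\mathbb E\|\tilde\rho-g\|_*\le C_*\tau_0^{1/10}$. The event
$$A_0=\big\{\|\tilde\rho-g\|_*\le\tau_0^{1/15}\big\}$$
thus has probability at least $1-C_*\tau_0^{1/30}$.

We obtain $\bar\rho^N_{\tau_0}$ from $\tilde\rho$ by dividing all masses by $\langle\tilde\rho,x\rangle$. On $A_0$ this number is $1+O(\tau_0^{1/15})$, so that $d_0\le C_*\tau_0^{1/15}\le\tau_0^{1/20}$.

*Propagation.* Let $A_{k+1}=A_k\cap\{m_k\le\tau_k^{1/15}\}$. We claim that $d_k\le\tau_k^{1/20}$ on $A_k$. Indeed, if this holds at rank $k$, then Lemma 4.1 gives on $A_{k+1}$
$$d_{k+1}\le C_1\tau_k^{1/20}+C_B\tau_k^{1/15}\le2C_1\tau_k^{1/20}\le\tau_{k+1}^{1/20}.$$
In particular $\|\bar\rho^N_{\tau_k}\|\le10$ on $A_k$.

*Moments.* We show that $y_k=\mathbb E[\langle\bar\rho^N_{\tau_k},W^+\rangle;A_k]$ is bounded. Clearly $y_0\le C_*$. On $A_k$, consider the process $\rho_s$ associated with $t=\tau_k$. Stop it as soon as the total merging rate of some particle falls below $7/(4s)$. By Lemma 4.1, on $A_{k+1}$ all these rates are at least $15/(8s)-6\tau_k$, so the process is not stopped on that event.

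Before stopping, the inequality $(x+y)^{-1/2}\le(xy)^{-1/4}$ shows that the drift of $s^{7/4}\langle\rho_s,x^{-1/2}\rangle$ is at most $3s^{7/4}\langle\rho_s,x^{-1/4}\rangle^2\le C_*$. The dilation $D_B$ multiplies the moment of order $-1/2$ by $B^{3/2}$, and the moment of order $3$ by $B^{-2}$. Together with Lemma 4.2 this gives
$$y_{k+1}\le B^{-1/4}y_k+C_*,$$
so that $y_k\le C_*$.

*Conclusion.* Lemma 4.2 and Markov's inequality yield $\mathbb P(A_k\setminus A_{k+1})\le C_*\tau_k^{1/30}$. Summing a geometric series, we get
$$\mathbb P(A_k^c)\le C_*\tau_k^{1/30}. \tag{11}$$
Let $t\in[\tau_k,\tau_{k+1})$. On $A_{k+1}$, the first assertion of Lemma 4.1 gives $\|\bar\rho^N_t-\bar\mu_{t/t_N}\|_*\le C_*t^{1/20}$. $\square$

## 5 Non-uniqueness

### 5.1 The limit points

We give $\mathscr S$ the topology of a disjoint union over the number of particles. For $\alpha>0$, the configurations whose masses are all at least $\alpha$ form a compact set.

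Started from $n$ particles, the coalescent is a function of a Markov chain on the partitions of $\{1,\dots,n\}$, whose rates depend continuously on the initial masses. Its semigroup therefore preserves bounded continuous functions.

**Lemma 5.1.** *Every subsequence of $(X^N)$ has a further subsequence whose finite-dimensional distributions on $(0,\infty)$ converge to those of a standard coalescent. The shifted processes $X^N(\cdot-t_N)$ have the same limit.*

*Proof.* Let $t'\le t_*$. For $N$ large, pick $k$ with $\tau_k\in(t'/B,t']$. On $A_k$ we have $\langle\bar\rho^N_{\tau_k},x^{-1/4}\rangle\le10$, so all the masses of $X^N(\tau_k-t_N)$ are at least $10^{-4}(t'/B)^5$. This bound persists at later times, and by (11) it holds with probability at least $1-C_*(t')^{1/30}$.

Since $t'$ is arbitrary, the laws of $X^N(t)$ are tight for each $t>0$. The same bound controls the jump rate, so $\mathbb P(X^N(t)\ne X^N(t-t_N))\to0$.

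Extract a subsequence along which $X^N(B^{-k})$ converges in law for every $k$. By the continuity of the semigroup, all finite-dimensional distributions converge to those of a Markov process $X$ with the same transitions.

Finally, the drift of $\sum_iX^N_i(t)^2$ is at most $6$, and $\mathbb E\sum_iX_i^N(0)^2\to0$. Hence $\mathbb E\sum_iX_i(t)^2\le6t$. The largest mass is monotone in $t$, so it tends to $0$ almost surely as $t\downarrow0$. $\square$

### 5.2 Proof of Theorem 1.2

Set
$$F(T)=\langle\bar\mu_T,e_1\rangle=T^{-i\omega}\langle\bar\mu_T,1\rangle\,a(T).$$
By Proposition 3.1, $|F|$ stays in $[\frac14\sqrt\lambda,4\sqrt\lambda]$, and the derivative of $\arg F$ with respect to $\log T$ lies in $[-\omega-1,-\omega+1]$. The sequence $\arg F(1/t_N)$ thus tends to $-\infty$, while its increments tend to $0$.

For each $\theta\in[0,2\pi)$ we can therefore find a subsequence along which $F(1/t_N)$ tends to a number $z_\theta\ne0$ with argument $\theta$. By Lemma 5.1 we may assume that $X^N$ converges along it to a standard coalescent $X^{(\theta)}$. We now recover $z_\theta$ from the trajectory of $X^{(\theta)}$.

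Let $\mathcal R:\mathscr M_1\to\mathscr M_1$ be the map $\nu_1\mapsto D_B\nu_B$, where $\nu$ solves (3). Then $\mathcal R\bar\mu_T=\bar\mu_{BT}$. For $\mathbf x\in\mathscr S$ and $k\ge1$, define
$$Z_k(\mathbf x)=\Big\langle\mathcal R^k\Big(B^{-k}\sum_i\delta_{B^kx_i}\Big),\,e_1\Big\rangle.$$
By (9) and Gronwall's lemma, $Z_k$ is a continuous function on $\mathscr S$. It does not depend on $\theta$.

Take $k$ large and $t=B^{-k}\ge t_N$. By Theorem 1.4, with probability at least $1-C_*B^{-k/30}$,
$$\|\bar\rho^N_t-\bar\mu_{t/t_N}\|_*\le C_*B^{-k/20}.$$
On this event we apply Lemma 4.1 $k$ times, with $m=0$. After $j\le k$ applications of $\mathcal R$, the distance is at most $C_*C_1^jB^{-k/20}\le C_*2^{-k}$. It thus stays below $\varepsilon_B$, as the lemma requires. Since $|e_1|_\eta\le2$, we obtain
$$\mathbb P\Big(\big|Z_k\big(X^N(B^{-k}-t_N)\big)-F(1/t_N)\big|>C_*2^{-k}\Big)\le C_*B^{-k/30}.$$
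Letting $N\to\infty$ along the subsequence gives
$$\mathbb P\Big(\big|Z_k\big(X^{(\theta)}(B^{-k})\big)-z_\theta\big|>C_*2^{-k}\Big)\le C_*B^{-k/30}.$$
By the Borel–Cantelli lemma, $Z_k(X^{(\theta)}(B^{-k}))\to z_\theta$ almost surely. The numbers $z_\theta$ are distinct, so the laws of the processes $X^{(\theta)}$ are mutually singular. $\square$

## 6 Appendix

### 6.1 Proof of Lemma 2.2

We use the following form of the Riemann–Lebesgue lemma. Let $I$ be an open interval, $u\in L^1(I)$ and $\omega_n\to\infty$. Let $\Theta_n$ be real functions such that $\Theta_n'$ converges in $C^1_{\rm loc}(I)$ to a function with isolated zeros. Let $b_n$ be functions bounded by $1$ whose derivatives are locally uniformly bounded. Then
$$\int_Ie^{i\omega_n\Theta_n}\,b_n\,u\longrightarrow0.$$
To see this, approximate $u$ by smooth functions with compact support away from the zeros, and integrate by parts. Below, the factors $\chi_j$ play the role of $b_n$.

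If $l\ne j$ then $\langle e_{-j}f_s,e_l\rangle=o(1)$, which settles the case of $P^l_{s'}P^j_s$.

Assume now that $(l,j)\neq(0,0)$. We have
$$\|P^l_{s'}G^j_s\delta_x\|=\|f_{s'}\|\,\Big|\int\chi_j(x,y)\,e_l(x+y)e_{-j}(y)f_s(y)\,dy\Big|.$$
The derivative of the phase is $\frac l{x+y}-\frac jy$, a non-zero rational function of $y$. The right-hand side is thus bounded, and it is $o(1)$ locally uniformly in $x\in(0,\infty)$. As $W$ tends to infinity at $0$ and at $\infty$, its ratio to $W(x)$ is $o(1)$ uniformly in $x$.

Next, the density of $G^l_{s'}G^j_s\delta_x$ at the point $x+z$, $z>0$, has the same modulus as
$$I(x,z)=\int_0^z\chi_j(x,y)\chi_l(x+y,z-y)\,e_l(x+y)e_{-l}(z-y)e_{-j}(y)\,f_s(y)f_{s'}(z-y)\,dy.$$
The derivative of the phase is now $\frac l{x+y}+\frac l{z-y}-\frac jy$. For every $x\in[0,\infty]$ this is a non-zero rational function of $y$, since it has a pole at $z$ if $l\ne0$ and a pole at $0$ otherwise. By compactness of $[0,\infty]$, we get $\sup_x|I(x,z)|=o(1)$ for each $z$.

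By (4), the operator norm of $G^l_{s'}G^j_s$ is at most $4\int W(z)\sup_x|I(x,z)|\,dz$. This is $o(1)$ by dominated convergence. The product $G^l_{s'}P^j_s$ leads to the same integral with $x=0$ and without the factor $\chi_j$. $\square$

### 6.2 Proof of Lemma 2.3

Let $\phi_q(x)=1-e^{-qx}$. Then $\Delta\phi_q(x,y)=-\phi_q(x)\phi_q(y)$ and $\langle f_s,\phi_q\rangle=q/(1+sq)$. For the kernel $2$, the linearised equation becomes
$$\partial_s\langle h_s,\phi_q\rangle=-\frac{2q}{1+sq}\langle h_s,\phi_q\rangle.$$
Therefore
$$\langle L^0_B\delta_x,\phi_q\rangle=B\big(1-e^{-qx/B}\big)\Big(\frac{1+q/B}{1+q}\Big)^2.$$
Set $\alpha=x/B$, $\beta=1-1/B$ and $\Gamma(y)=ye^{-y}$, and extend $f_1$ and $\Gamma$ by $0$ to the negative half-line. Inverting the transform, we find that on $(0,\infty)$
$$L^0_B\delta_x=\frac1B\delta_\alpha+2\beta\big(f_1(\cdot-\alpha)-f_1\big)+B\beta^2\big(\Gamma(\cdot-\alpha)-\Gamma\big).$$
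Treating separately the regions $y<\alpha$ and $y>\alpha$, we get
$$\|f_1(\cdot-\alpha)-f_1\|\le C(\alpha^{3/4}+\alpha^2),\qquad\|\Gamma(\cdot-\alpha)-\Gamma+\alpha\Gamma'\|\le C(\alpha^{7/4}+\alpha^2).$$
Since also $W(\alpha)/B\le B^{-3/4}W(x)$, it follows that
$$\|L^0_B\delta_x+\beta^2x\,\Gamma'\|\le CB^{-3/4}W(x).$$
Integrating against $h(dx)$ proves the lemma. $\square$

## References

[1] Aldous, D. J.: Brownian excursions, critical random graphs and the multiplicative coalescent. *Ann. Probab.* **25** (1997).

[2] Aldous, D. J.: Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists. *Bernoulli* **5** (1999).

[3] Aldous, D. J. and Limic, V.: The entrance boundary of the multiplicative coalescent. *Electron. J. Probab.* **3** (1998).

[4] Aldous, D. J. and Pitman, J.: Inhomogeneous continuum random trees and the entrance boundary of the additive coalescent. *Probab. Theory Related Fields* **118** (2000).

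[5] Bonacini, M., Niethammer, B. and Velázquez, J. J. L.: Solutions with peaks for a coagulation-fragmentation equation. Part II: aggregation in peaks. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **38** (2021).

[6] Cañizo, J. A., Mischler, S. and Mouhot, C.: Rate of convergence to self-similarity for Smoluchowski's coagulation equation with constant coefficients. *SIAM J. Math. Anal.* **41** (2010).

[7] Cañizo, J. A. and Throm, S.: The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel. *J. Differential Equations* **270** (2021).

[8] Evans, S. N. and Pitman, J.: Construction of Markovian coalescents. *Ann. Inst. H. Poincaré Probab. Statist.* **34** (1998).

[9] Fournier, N.: Standard stochastic coalescence with sum kernels. *Electron. Commun. Probab.* **11** (2006).

[10] Herrmann, M., Niethammer, B. and Velázquez, J. J. L.: Instabilities and oscillations in coagulation equations with kernels of homogeneity one. *Quart. Appl. Math.* **75** (2017).

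[11] Kingman, J. F. C.: The coalescent. *Stochastic Process. Appl.* **13** (1982).

[12] Lasota, A. and Yorke, J. A.: On the existence of invariant measures for piecewise monotonic transformations. *Trans. Amer. Math. Soc.* **186** (1973).

[13] Laurençot, Ph., Niethammer, B. and Velázquez, J. J. L.: Oscillatory dynamics in Smoluchowski's coagulation equation with diagonal kernel. *Kinet. Relat. Models* **11** (2018).

[14] Leyvraz, F.: Scaling theory and exactly solved models in the kinetics of irreversible aggregation. *Phys. Rep.* **383** (2003).

[15] Lushnikov, A. A.: Coagulation in finite systems. *J. Colloid Interface Sci.* **65** (1978).

[16] Marcus, A. H.: Stochastic coalescence. *Technometrics* **10** (1968).

[17] Menon, G. and Pego, R. L.: Approach to self-similarity in Smoluchowski's coagulation equations. *Comm. Pure Appl. Math.* **57** (2004).

[18] Norris, J. R.: Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent. *Ann. Appl. Probab.* **9** (1999).

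[19] Norris, J. R.: A consistency estimate for Kac's model of elastic collisions in a dilute gas. *Ann. Appl. Probab.* **26** (2016).

[20] Stein, E. M.: *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals.* Princeton University Press, 1993.
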